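\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[ruled,vlined]{algorithm2e}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Su}{\mathcal{S}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Uniformization of Polyhedral Surfaces in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm that computes the conformal metric of constant curvature of a closed polyhedral surface of any genus, with relative error $\eps$ at every point, in expected time $n\log^{O(1)}(n\varrho/\eps)$. Here $n$ is the number of Delaunay faces and $\varrho$ is their aspect ratio. The same bound holds for the conformal map of a polyhedral sphere onto the round sphere, and of a polyhedral disk onto a triangle. To our knowledge, even a bound polynomial in $n$ and $\log(1/\eps)$ was not previously known for these problems.
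\end{abstract}
\maketitle

\section{Introduction}

Gluing finitely many Euclidean triangles along edges of equal length produces a polyhedral surface $\Su$, and an oriented polyhedral surface is a Riemann surface. If $\Su$ is closed and $|ds|$ is its piecewise flat metric, then some conformal metric $e^{f}|ds|$ is smooth and has constant curvature $1$, $0$ or $-1$. If $\Su$ is a disk, then it has a conformal map $\Psi$ onto an equilateral triangle. This paper is about the cost of computing $f$ and $\Psi$.

For planar polygons the question was answered by Bishop \cite{Bishop}, who computes the conformal map onto a simple $n$-gon, with quasiconformal error $\eps$, in time $O(n\log\frac1\eps\log\log\frac1\eps)$. His method relies on the medial axis and on multipole expansions in the plane. Much less is known for surfaces. Lipman \cite{Lipman} gave the first algorithm proved to converge to $\Psi$ for general polyhedral disks. It searches through exponentially many convex programs and comes with no error bound. Convergence has since been established in several settings for discrete conformal maps, notably for the discrete uniformization of Gu, Luo, Sun and Wu \cite{GLSW}; see \cite{GLW,LSW,WZ,LWZ,GS,LL}. The error bounds in \cite{WZ,LWZ} are linear in the mesh size, so they call for about $\eps^{-2}$ triangles, which is exponential in the number of digits requested. High order methods for Laplace's equation \cite{GB,Volkov} converge exponentially on a fixed polygon, with constants that depend on the polygon. Equilateral surfaces are often uniformized numerically to very high precision \cite{SV,Beffara}, but we know of no running time bounds for those methods.

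We obtain a bound of Bishop's type for polyhedral surfaces of every genus. Our input is a closed, connected, oriented surface $\Su$ with vertex set $\V$, given by the edge lengths of an intrinsic \emph{Delaunay} triangulation: the two angles facing each edge sum to at most $\pi$. Loops and multiple edges are allowed. Every polyhedral surface has such a triangulation \cite{BS}. We write $n$ for the number of faces, and $\varrho$ for the length of the longest edge divided by the shortest altitude of a face. Nothing is assumed about angles, vertex degrees or genus.

\begin{thm}\label{thm:main}
There are an absolute constant $C$ and a randomized algorithm with the following property. Given $\Su$ and $0<\eps<\frac12$, the algorithm builds a data structure in expected time $O(n\log^C(n\varrho/\eps))$. For any $x\in\Su\setminus\V$, the structure returns in time $O(\log^C(n\varrho/\eps))$ a number $\tilde f(x)$ with
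$$|\tilde f(x)-f(x)|\le\eps,$$
where $e^f|ds|$ is a conformal metric of constant curvature $1$, $0$ or $-1$ on $\Su$.
\end{thm}

In genus at least two $f$ is unique. In genus zero and one the algorithm fixes a normalization. We also compute the uniformizing maps of spheres and disks.

\begin{thm}\label{thm:maps}
The following can be evaluated with the same time bounds.
\begin{enumerate}
\item The function $f$, with error $\eps$, for a conformal flat metric $e^f|ds|$ with any prescribed cone angles at $\V$ that satisfy the Gauss--Bonnet relation.
\item If $\Su$ is a sphere, the conformal map $F:\Su\to\C\cup\{\infty\}$ taking three given vertices to $0,1,\infty$, with relative error $\eps$.
\item If $\Su$ is the double of a polyhedral disk, the conformal map $\Psi$ of that disk onto a fixed equilateral triangle, taking three given positively ordered boundary vertices to the corners, with error $\eps$ on the closed disk.
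\end{enumerate}
\end{thm}

Part (3) is the problem of \cite{Lipman}, except that we evaluate $\Psi$ itself instead of producing a simplicial approximation of it.

A few words on the meaning of these statements. As in \cite{Bishop}, a unit of time is an exact arithmetic operation, a comparison, or an evaluation of the complex $\exp$ or $\log$. Randomness affects only the running time; the output is always correct. The density $e^f$ can be exponentially small in $n$ on long protrusions of $\Su$, a phenomenon known as crowding, and Theorem \ref{thm:main} gives it with small \emph{relative} error there too. A triangulation that is not Delaunay must be converted first. Dubois \cite{Dubois} computes the Delaunay triangulation on the cone points in time polynomial in the number of triangles and the logarithm of the aspect ratio. Our exponent $C$ is large, and we make no claim of practical efficiency. For simple planar polygons Bishop's bound is better.

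The proof has four parts. In Section \ref{s:structure} we cover $\Su$ by nearly linearly many immersed disks and discretize the Laplacian by a mean value formula that is exponentially accurate and has positive weights. Section \ref{s:regularity} bounds the functions to be computed. The positive weights define a random walk, and in Section \ref{s:approximation} we bound its hitting times. This gives stability and lets us use the fast solvers of \cite{CKK,AJSS}. Section \ref{s:algorithms} contains two algorithms. The first is linear and covers genus zero and one. The second solves Liouville's equation by Newton's method. The difficulty there is to keep the number of iterations polylogarithmic. We show that a flat cone metric and a bottleneck path computation determine the hyperbolic metric up to a polynomial factor, and that this is a good enough starting point.

Some of the ingredients have classical precedents. Coupling overlapping disks through quadrature is the idea of Volkov's block method \cite{Volkov}, and our walk is a relative of the walk on spheres \cite{Muller}. Gaining accuracy by sampling $\Delta u$ at several points goes back to Collatz \cite{Collatz}, and the monotonicity of Newton's method for convex equations to Kalaba \cite{Kalaba}. Bishop's algorithm also follows a geometric first guess by a Newton iteration, although both steps differ from ours.

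\section{The conformal structure and its discretization}\label{s:structure}

We write $\DD_r=\{|\zeta|<r\}$ and $\DD=\DD_1$. Let $C_0$ be a large absolute constant and set
$$D=\lceil C_0\log^2(n\varrho/\eps)\rceil,\qquad \ell=\log(n\varrho D),\qquad \delta=D^{-9},\qquad \xi=2^{-D/2}.$$
The letter $E$ stands for a quantity $e^{C\ell}=(n\varrho D)^C$, where $C$ may change from line to line. This $C$, and all constants in the $O$-notation, are absolute and independent of $C_0$. Since $\ell\log D=o(D)$ as $C_0\to\infty$, we can choose $C_0$ so that
\begin{equation}\label{e:D}
E\le D^{O(\ell)}\le 2^{D/4}\quad\text{and}\quad E\xi\le\eps
\end{equation}
for each of the finitely many constants that occur. We aim for time $nD^{O(1)}$, and $D^{O(1)}$ per query.

Scale $\Su$ so that the shortest altitude is $2$. Then the edges have lengths in $[2,2\varrho]$, the circumradii are at most $\varrho^2$, and the area is at most $E$. The cone angle $\theta_v$ at a vertex $v$ lies in $[1/\varrho,\pi n]$. Put $\gamma_v=2\pi/\theta_v$, so that $\sum_v1/\gamma_v=n/2$, and put $d(x)=\dist(x,\V)$. The open unit balls $\Omega_v$ about the vertices are disjoint, and each is a union of sectors at corners of faces. The conformal coordinate $w_v:\Omega_v\to\DD$ is given in polar coordinates by $w_v=d^{\gamma_v}e^{i\gamma_v\vartheta}$. Thus
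\begin{equation}\label{e:ds}
|ds|=\gamma_v^{-1}|w_v|^{1/\gamma_v-1}|dw_v|.
\end{equation}
For $x\notin\V$ the exponential map $\exp_x:\DD_{d(x)}\to\Su\setminus\V$ is a local isometry. It need not be injective.

The Voronoi diagram of $\V$ is dual to the Delaunay triangulation \cite{BS}. Joining each vertex to the corners of its Voronoi cell cuts $\Su$ into at most $3n$ triangles, which we call \emph{wedges}. They are read off from the edge lengths in linear time. On a wedge, $d$ is the distance to the apex. The Voronoi edges form a connected graph in $\{d\ge1\}$, of total length at most $E$, whose complement is a union of disks.

\begin{lem}\label{lem:geometry}
Any two points of $\{d\ge\frac18\}$ are joined in this set by a path of length at most $E$. If $d(x)\ge\frac18$, then $\exp_x$ is injective on $\DD_{1/E}$. In particular, closed curves shorter than $1/E$ are contractible.
\end{lem}
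\begin{proof}
For the first claim, move radially out to the Voronoi graph and then along it.

Suppose that $\exp_x y=\exp_x y'$ for distinct $y,y'\in\DD_r$, where $r\le\frac1{16}$. There is a rigid motion $h$ with $h(y)=y'$ and $\exp_x\circ h=\exp_x$ wherever both sides are defined. It has no fixed point in $\DD_{d(x)}$, because $\exp_x$ is locally injective. Hence its displacement varies by at most a factor $3$ on $\DD_{d(x)/2}$, and is at most $6r$ there. Shrinking the incircle of a face containing $x$ towards $x$ gives a disk of radius $1/E$ in $\DD_{1/16}$ on which $\exp_x$ is injective. Therefore $r\ge1/E$.

Finally, a short closed curve lies in an embedded flat disk or in some $\Omega_v$.
\end{proof}

A \emph{chart} is a holomorphic immersion $\vphi_i:\DD_8\to\Su$ of one of the following three types. We define $\lambda_i$ by $\vphi_i^*|ds|=e^{\lambda_i}|d\zeta|$; it is an explicit elementary function.

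\smallskip
\paragraph{\textbf{Vertex charts}} For $v\in\V$, let $\vphi_v(\zeta)=w_v^{-1}(\zeta/8)$.

\paragraph{\textbf{Cone charts}} Let $s(w)=\min\{|w|,1-|w|\}$. A cone chart at $v$ has a center $b$ with $\delta/8\le|b|\le2^{-\gamma_v}$, and is given by $\zeta\mapsto w_v^{-1}(b+s(b)\zeta/8)$.

\paragraph{\textbf{Flat charts}} A flat chart has a center $a$ in a known wedge, with $d(a)\ge0.49$, and is given by $\zeta\mapsto\exp_a(d(a)\zeta/8)$.

\begin{lem}\label{lem:atlas}
In time $nD^{O(1)}$ one can construct a family of $nD^{O(1)}$ charts, including all vertex charts, and a procedure with the following property. Given $x\in\Su$, either as a point of a face or as $\vphi_i(\zeta)$ with $|\zeta|\le1$, the procedure finds in time $D^{O(1)}$ a pair $(j,z)$ with $\vphi_j(z)=x$ and $|z|\le\delta$. If $x\in\Omega_v$ and $d(x)\le\frac12$, then $j$ is the vertex chart or a cone chart at $v$. Otherwise $j$ is flat.
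\end{lem}

We call $(j,z)$ the \emph{address} of $x$. A flat chart may cross many faces and wind many times around a thin part of $\Su$, so the construction takes some care. It is given in Appendix \ref{a:atlas}.

We turn to the mean value formula. Call a real function $q$ on $\DD_3$ \emph{tame} if $q(\zeta)=\hat q(\zeta,\bar\zeta)$, where $\hat q$ is holomorphic and bounded by $E$ on $\DD_3\times\DD_3$. A harmonic function bounded by $E$ on $\DD_4$ is tame. By Cauchy's estimates, a tame function is within $E2^{-D}$ of its Taylor polynomial of degree $D$ in $C^2(\overline\DD)$.

\begin{lem}\label{lem:mean}
There are $O(D^3)$ points $\eta_m\in\DD$, numbers $r_m>0$, and weights $p_m(z)$ for $|z|\le\delta$, all computable in time $D^{O(1)}$, such that every tame $q$ satisfies
\begin{equation}\label{e:mean}
q(z)=\sum_mp_m(z)\,q(\eta_m)-\sum_mr_m\,\Delta q(\eta_m)+O(E2^{-D}).
\end{equation}
They satisfy
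$$\sum_mp_m(z)=1,\qquad \sum_mr_m=\tfrac1{16},\qquad p_m(z)\ge\tfrac12p_m(0)\ge\max\{2r_m,D^{-6}\}.$$
Moreover $|\eta_m|\ge10\delta$, and every point of $\partial\DD$ is within $\frac1{10}$ of some $\eta_m$.
\end{lem}
\begin{proof}
Let $\nu$ be the distribution of $\eta=\sqrt{t_1t_2}\,e^{i\vartheta}$, where $t_1,t_2\in[0,1]$ and $\vartheta\in[0,2\pi]$ are independent and uniform. Its density is $\pi^{-1}\log|\eta|^{-2}$. Every polynomial $q$ in $\zeta,\bar\zeta$ satisfies
\begin{equation}\label{e:identity}
q(0)=\Ex\Big[q(\eta)-\tfrac14(1-t_1)(1-t_2)\,\Delta q(\eta)\Big].
\end{equation}
By rotational symmetry it suffices to check this for $q=|\zeta|^{2k}$ with $k\ge1$. Then $\Delta q=4k^2|\zeta|^{2k-2}$, and both terms have expectation $(k+1)^{-2}$.

Discretize $\vartheta$ by $2D+1$ equally spaced values. Discretize $t_1$ and $t_2$ by Fej\'er's rule \cite{Fejer}, which has nodes $\sin^2(\beta_k/2)$, where $\beta_k=(2k-1)\pi/(4D)$ and $1\le k\le2D$, and weights
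$$\frac1{2D}\Big(1-2\sum_{j=1}^{D}\frac{\cos2j\beta_k}{4j^2-1}\Big)\ge\frac1{2D(2D+1)}.$$
This rule is exact in degrees below $2D$. We obtain points $\eta_m$, placed as claimed, and weights $\omega_m\ge2D^{-6}$ that integrate polynomials of degree $2D$ exactly against $\nu$. Let $r_m=\frac14(1-t_1)(1-t_2)\omega_m$, with the values of $t_1,t_2$ belonging to $\eta_m$. The discrete form of \eqref{e:identity} is exact in degree $D$.

Let $K$ be the reproducing kernel in $L^2(\nu)$ of the real polynomials of degree at most $D$. For such polynomials, Kellogg's inequality \cite{Kellogg} states that $\sup_\DD|\nabla q|\le D^2\sup_\DD|q|$. So $|q|$ exceeds half its maximum on a set of $\nu$-measure at least a constant times $D^{-6}$, and $\sup_\DD|q|=O(D^3)\|q\|_{L^2(\nu)}$. It follows that
\begin{equation}\label{e:kernel}
|K|=O(D^6),\qquad|\nabla K|=O(D^8)\qquad\text{on }\overline\DD\times\overline\DD.
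\end{equation}
Set $p_m(z)=\omega_m\big(1+K(z,\eta_m)-K(0,\eta_m)\big)$. Then $p_m(0)=\omega_m$, and $p_m(z)\ge\omega_m/2$ for $|z|\le D^{-9}$. The correction adds $q(z)-q(0)$ to the quadrature sum. Hence \eqref{e:mean} holds with no error in degree $D$, and Taylor approximation finishes the proof.
\end{proof}

A \emph{node} is a pair $x=(i,m)$, which we also regard as the point $\vphi_i(\eta_m)\in\Su\setminus\V$. We denote its address by $(j(x),z(x))$. Define matrices $P$ and $R$, indexed by the nodes, by
$$P\big(x,(j(x),m)\big)=p_m(z(x)),\qquad R\big(x,(j(x),m)\big)=r_m,$$
all other entries being zero. They have $nD^{O(1)}\le E$ nonzero entries. The matrix $P$ is stochastic, and $0\le2R\le P$. A \emph{path} is a sequence of nodes $x_0,x_1,\dots$ with $P(x_k,x_{k+1})>0$.

\section{Regularity}\label{s:regularity}

We now check that the functions we want are tame. Bounds as weak as $E$ are enough, because they are multiplied by $2^{-D}$ in \eqref{e:mean}.

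Let $o\in\V$, and let $\alpha_v$, $v\in\V$, be real numbers with $\sum\alpha_v=0$ and $|\alpha_v|\le E$. The \emph{potential} of $(\alpha,o)$ is the unique harmonic function $H$ on $\Su\setminus\V$ such that each regular part $H-\alpha_v\log|w_v|$ is harmonic on $\Omega_v$, and the regular part at $o$ vanishes at $o$. Write
$$H\circ\vphi_i=h_i+s_i,$$
where $s_v(\zeta)=\alpha_v\log|\zeta/8|$ for vertex charts, and $s_i=0$ for the other charts.

\begin{lem}\label{lem:potential}
We have $|H|\le E$ on $\{d\ge\frac18\}$, and $\big|H-\alpha_v\log|w_v|\big|\le E$ on $\Omega_v$. Consequently each $h_i$ is tame, and $|H|\le E$ at all nodes.
\end{lem}
\begin{proof}
By linearity we may assume that two of the $\alpha_v$ are $1$ and $-1$, and that the others vanish. Let $M$ be the oscillation of $H$ on $\{d\ge\frac18\}$. By the maximum principle for the regular parts, the oscillation on $\{d\ge\frac1{16}\}$ is at most $M+E$. The flux of $H$ through each regular level set is $2\pi$. So by the coarea formula, the Dirichlet energy of $H$ on $\{d\ge\frac1{16}\}$ is at most $2\pi(M+E)$.

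The mean value inequality on the embedded disks of Lemma \ref{lem:geometry} gives $|\nabla H|\le E\sqrt{M+E}$ on $\{d\ge\frac18\}$. Integrating along the paths of that lemma, we get $M\le E\sqrt{M+E}$, and so $M\le E$. The regular parts take their values between the extremes of $H$ on $\{d=1\}$, and one of them vanishes at $o$. This proves both bounds. For the last sentence, note that on $\DD_4$ a flat chart has $d\ge\frac18$ and a cone chart has $|w_v|\ge\delta/16$.
\end{proof}

For the rest of this section $\Su$ has genus $g\ge2$, and $e^f|ds|$ is its hyperbolic metric. Write this metric as $e^{u_i}|d\zeta|$ in chart $i$, and as $e^{\sigma_v}|dw_v|$ on $\Omega_v$. Then $u_i=f\circ\vphi_i+\lambda_i$ and $\Delta u_i=e^{2u_i}$.

A conformal embedding $\DD\to\Su$ lifts to a univalent map of $\DD$ into the Poincar\'e disk that fixes $0$. By Koebe's distortion theorem and the Schwarz lemma, the pulled back metric $e^\sigma|dw|$ satisfies
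\begin{equation}\label{e:koebe}
|\sigma(w)-\sigma(0)|\le4\log\frac2{1-|w|}.
\end{equation}

\begin{lem}\label{lem:hyperbolic}
\begin{enumerate}
\item The hyperbolic injectivity radius is at least $1/E$.
\item We have $|f|\le E$ on $\{d\ge\frac18\}$, and $|\sigma_v|\le E$ on $\Omega_v\cap\{d\le\frac12\}$.
\item Each $u_i$ is tame, and $u_i\le-1$ on $\overline\DD$.
\item If $\Lambda>0$ and $u_i\le-3\Lambda$ at some point of $\overline\DD$, then $u_i\le1-\Lambda$ on $\overline\DD$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By the collar theorem \cite{Buser}, the homotopy class of a simple closed geodesic of length $l\le1$ has extremal length $O(l)$. The flat area is at most $E$, so this class contains a curve of flat length at most $E\sqrt l$. Lemma \ref{lem:geometry} gives $l\ge1/E$.

(2) By \eqref{e:koebe} and Lemma \ref{lem:geometry}, the oscillation of $f$ on $\{d\ge\frac18\}$ is at most $E$. The Schwarz lemma gives $e^f\le2/d$. The Voronoi graph contains a noncontractible loop of flat length at most $E$, and by (1) we have $e^f\ge1/E$ somewhere on that loop. This bounds $f$. By \eqref{e:ds}, $|\sigma_v|\le E$ where $d=\frac12$. Since $1-2^{-\gamma_v}\ge1/E$, inequality \eqref{e:koebe} gives $|\sigma_v|\le E$ wherever $1-|w_v|\ge\frac12(1-2^{-\gamma_v})$.

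(3) The estimates just made give $|u_i|\le E$ on $\DD_4$. Lift $\vphi_i$ to $\Phi:\DD_8\to\DD$ with $\Phi(0)=0$. Then $|\Phi(\zeta)|\le|\zeta|/8$ and
$$u_i=\log2+\log|\Phi'|-\log(1-|\Phi|^2).$$
The last term is tame. The middle term is harmonic and bounded by $E$ on $\DD_4$, so it is tame too. The Schwarz lemma gives $e^{u_i}\le16/63$ on $\overline\DD$.

(4) On $\DD_4$ we have $|\Phi'|\le\frac16$, so $-\log|\Phi'|$ is positive and harmonic there. By Harnack's inequality it varies by less than a factor $3$ on $\overline\DD$. On that disk $0\le u_i-\log|\Phi'|\le1$.
\end{proof}

\section{Approximation}\label{s:approximation}

Next we show that the small error in \eqref{e:mean} stays small when the discrete equations are solved. Fix $o\in\V$. A node $x$ is \emph{terminal} if $j(x)$ is the vertex chart of $o$. A matrix $A$ is \emph{admissible} if $P/2\le A\le P$ and its terminal rows have sums at most $1-1/E$.

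\begin{thm}\label{thm:stability}
Start the Markov chain with transition matrix $P$ at any node, and let $\tau$ be the first time at which it is terminal. Then $\Ex\tau\le D^{O(\ell)}$. If $A$ is admissible, then $\sum_kA^k$ converges and $\|(I-A)^{-1}\|_\infty\le D^{O(\ell)}$.
\end{thm}
\begin{proof}
Call a node $x$ \emph{central} if $j(x)$ is a vertex chart. We first find a path of length $O(\ell)$ from any node to a central one.

Suppose that $j(x)$ is flat, with center $a$. Move to a node of this chart that is within $\frac1{10}$ of the point of $\partial\DD$ in the direction of the nearest vertex. There $d\le(\frac78+\frac1{80})d(a)$. If the next chart is flat, its center $a'$ therefore has $d(a')\le0.9\,d(a)$. After $O(\ell)$ steps the chart is not flat.

Suppose that $j(x)$ is a cone chart, with center $b$. Move to a node within $\frac1{10}$ of $-b/|b|$. The next chart is the vertex chart, or a cone chart at the same vertex with $|b'|\le|b|-s(b)/10$. Since all centers have $s(b)\ge1/E$, this also ends after $O(\ell)$ steps.

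Thus there is $k=O(\ell)$ such that, given the past, each block of $k$ consecutive times contains a central node with probability at least $\kappa=D^{-6k}$.

Let $W$ be the potential with $\alpha_v=-1$ for all $v\ne o$. Apply \eqref{e:mean} to its tame parts $h_i$. At a node that is not central, $|W-PW|\le E2^{-D}$. At a central node that is not terminal,
$$(W-PW)(x)=\sum_mp_m(z(x))\log\frac{|\eta_m|}{|z(x)|}+O(E2^{-D})\ge1.$$
Let $t$ be a multiple of $k$, put $\tau_t=\min\{\tau,t\}$, and let $Z$ count the central nodes visited before time $\tau_t$. Summing these estimates along the chain and using $|W|\le E$ gives
$$\Ex Z\le E+E2^{-D}\,\Ex\tau_t.$$
At least $\tau_t/k$ blocks begin before $\tau_t$. If such a block contains a central node, then the first one is either counted by $Z$ or occurs at time $\tau$. Hence $\Ex Z+1\ge\kappa\,\Ex\tau_t/k$. By \eqref{e:D}, $E2^{-D}\le\kappa/(2k)$. Therefore $\Ex\tau_t\le Ek/\kappa=D^{O(\ell)}$, and we let $t\to\infty$.

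The row sums of $\sum_kA^k$ are the expected lifetimes of the chain in which a step from $x$ to $y$ survives with probability $A(x,y)/P(x,y)$. Each visit to a terminal node kills this chain with probability at least $1/E$. So the lifetimes are at most $E(1+\max\Ex\tau)$.
\end{proof}

We use the following result on linear systems. It is \cite[Theorem 2]{AJSS}, run with the solver for diagonally dominant systems of \cite{CKK}.

\begin{thm}[\cite{AJSS,CKK}]\label{thm:solver}
Let $A$ be a nonnegative square matrix with spectral radius less than $1$, whose dimension and number of nonzero entries are at most $m$. Let $B$ be a given upper bound for $\|(I-A)^{-1}\|_1$ and $\|(I-A)^{-1}\|_\infty$. Given $b$ and $0<\eps'<1$, a randomized algorithm running in time $m\log^{O(1)}(mB/\eps')$ finds, with probability at least $\frac12$, a vector $y$ with $\|(I-A)y-b\|_2\le\eps'\|b\|_2$.
\end{thm}

We check the residual and repeat the call until it succeeds. By Theorem \ref{thm:stability}, if $A$ is admissible and $\|b\|_\infty\le E$, this finds $(I-A)^{-1}b$ with error at most $2^{-D}$ in each entry, in expected time $nD^{O(1)}$. This is our only use of randomness.

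\begin{prop}\label{prop:linear}
After preprocessing in expected time $nD^{O(1)}$, a potential $H$ can be evaluated with error $\xi$ at any point of $\Su\setminus\V$ in time $D^{O(1)}$. The same holds for its regular parts at the vertices.
\end{prop}
\begin{proof}
Since $h_o(0)=0$, formula \eqref{e:mean} gives $\sum_mp_m(0)h_o(\eta_m)=O(E2^{-D})$. Let $A$ be obtained from $P$ by replacing $p_m(z(x))$ with $p_m(z(x))-\frac14p_m(0)$ in the terminal rows. Then $A$ is admissible. By \eqref{e:mean}, the vector of values of $H$ at the nodes satisfies $H=AH+b+O(E2^{-D})$, where
$$b(x)=s_j(z(x))-\sum_mA\big(x,(j,m)\big)s_j(\eta_m),\qquad j=j(x).$$
The vector $b$ is explicit, and it is bounded by $E$ because $H$ is. Solving $(I-A)y=b$ gives the node values with error $D^{O(\ell)}2^{-D}\le\xi/2$. At a point with address $(j,z)$, we compute $h_j(z)$ from \eqref{e:mean} and add $s_j(z)$.
\end{proof}

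\section{Algorithms for uniformization}\label{s:algorithms}

\subsection{First algorithm (linear)}

\begin{proof}[Proof of Theorem \ref{thm:maps}]
(1) Let $\Theta_v>0$ be the prescribed angles, so that $\sum\Theta_v=\sum\theta_v$. By \eqref{e:ds}, the metric $e^H|ds|$ has these angles when $H$ is the potential with $\alpha_v=(\Theta_v-\theta_v)/2\pi$; compare \cite{Troyanov}. Apply Proposition \ref{prop:linear}.

(2) Let $F$ take $v_1,v_2,v_3$ to $0,1,\infty$. Then $H=\log|F|$ is the potential with $o=v_2$, $\alpha_{v_1}=1$, $\alpha_{v_3}=-1$ and all other $\alpha_v$ zero. It remains to find $\arg F$.

Let $h_i^*$ be the harmonic conjugate of $h_i$ that vanishes at $0$. Form the polynomial $\sum_m\omega_mK(\cdot,\eta_m)h_i(\eta_m)$ from the computed node values. This operation reproduces polynomials of degree $D$. By \eqref{e:kernel}, the result is within $E\xi$ of $h_i$ in $C^1(\overline\DD)$. Integrating its conjugate differential along radii gives $h_i^*$ on $\overline\DD$ with error $E\xi$.

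Put $\alpha_i=0$ for cone and flat charts. There are constants $c_i$, with $c_o=0$, such that
$$\arg F(\vphi_i(\zeta))\equiv\alpha_i\arg\zeta+h_i^*(\zeta)+c_i\pmod{2\pi}.$$
Each node $x=(i,m)$ determines $c_i-c_{j(x)}$ modulo $2\pi$, with error $E\xi$. By Theorem \ref{thm:stability}, these relations connect every chart to $o$. We propagate the $c_i$ along a spanning tree. There are at most $E$ charts, so the total error is again $E\xi$.

(3) By symmetry, $F$ maps the given disk onto the closed upper half-plane. Hence $\Psi$ is the composition of $F$ with the Schwarz--Christoffel map $z\mapsto\int_0^z(t(1-t))^{-2/3}dt$ and a fixed similarity. This last composition is H\"older continuous with exponent $\frac13$ in the chordal metric. It can be evaluated with error $\eps/2$ in time $\log^{O(1)}(1/\eps)$, by its Taylor and Puiseux series on finitely many fixed disks. Now apply (2) with a small multiple of $\eps^3$ in place of $\eps$.
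\end{proof}

\subsection{Second algorithm (iterative)}

Let $g\ge2$, and let $e^f|ds|$ again be the hyperbolic metric. For $o\in\V$, let $f_o$ be the potential with
$$\alpha_v=1-1/\gamma_v\quad(v\ne o),\qquad\alpha_o=2g-1-1/\gamma_o.$$
The metric $e^{f_o}|ds|$ is flat, with a single cone point at $o$. The difference $\psi=f-f_o$ is smooth on $\Su\setminus\{o\}$, and its hyperbolic Laplacian there equals $1$. We know only that $\psi$ is of size $E$ at the nodes, whereas Newton's method will need it with error $O(\ell)$. The first step is to choose $o$ where there is no crowding.

\begin{lem}\label{lem:base}
In expected time $nD^{O(1)}$ one can find a vertex $o$ with $\theta_o>2\pi$ and $\sigma_o(0)\ge-O(\ell)$.
\end{lem}
\begin{proof}
Call $v$ a saddle if $\theta_v>2\pi$. Saddles exist by the Gauss--Bonnet theorem. Let $Y$ be the set of nodes of those flat charts whose centers are within distance $0.6$ of a saddle. Compute $H=f_{o'}$ for an arbitrary vertex $o'$, and let $y\in Y$ maximize the computed value. Then $0.4\le d(y)\le0.7$ and $y\in\Omega_o$ for some saddle $o$. We show that this $o$ works.

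A point at distance $0.55$ from a saddle has its address in one of the charts just named. By \eqref{e:mean}, $H\le H(y)+1$ on the circles of radius $0.55$ about the saddles. Outside these circles $H$ is subharmonic, since $\alpha_v\ge0$ when $\theta_v\le2\pi$, so the same bound holds there. Inside the circle about a saddle $v$, the density of $e^H|ds|$ in the coordinate $w_v$ is subharmonic. By \eqref{e:ds} it is at most $ne^{H(y)+1}$. Hence the area of $e^H|ds|$ is at most $Ee^{2H(y)}$.

The hyperbolic disk of radius $1/E$ about $y$ is embedded, and the squared density of $e^H|ds|$ is subharmonic in its Poincar\'e coordinate. The mean value inequality gives
$$e^{2H(y)-2f(y)}\le Ee^{2H(y)},$$
that is, $f(y)\ge-O(\ell)$. Then $\sigma_o(w_o(y))\ge-O(\ell)$ by \eqref{e:ds}. Since $1-|w_o(y)|\ge1/E$, inequality \eqref{e:koebe} completes the proof.
\end{proof}

Fix this vertex $o$, and use it to define the terminal nodes. For a node $x$ put
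$$a(x)=f_o(x)+\lambda_{j(x)}(z(x))=u_{j(x)}(z(x))-\psi(x),$$
and define its \emph{bottleneck value}
$$t(x)=\min\Big\{\max_ka(x_k):\ x_0,x_1,\dots\text{ is a finite path from $x$ to a terminal node}\Big\}.$$
Proposition \ref{prop:linear} gives all the $a(x)$ with error $\xi$. Dijkstra's algorithm, with sums replaced by maxima, then gives all the $t(x)$ with error $\xi$ in time $nD^{O(1)}$.

\begin{prop}\label{prop:guess}
At every node, $|f(x)-f_o(x)+t(x)|=O(\ell)$.
\end{prop}
\begin{proof}
We must show that $|t+\psi|=O(\ell)$.

\emph{Upper bound.} In every chart $j$ other than the vertex chart of $o$, the function $f_o\circ\vphi_j+\lambda_j$ is harmonic and tame, by Lemma \ref{lem:potential} and \eqref{e:ds}. So $\psi\circ\vphi_j$ is tame and subharmonic. By \eqref{e:mean}, $\psi\le P\psi+E2^{-D}$ at all nonterminal nodes.

Start the chain at $x$, and stop it as soon as it is terminal or satisfies $\psi<\psi(x)-1$. By Theorem \ref{thm:stability}, the expected final value of $\psi$ is at least $\psi(x)-\xi$. Hence some path from $x$ to a terminal node has $\psi\ge\psi(x)-1$ throughout. Since $u_j\le-1$, we have $a\le-\psi(x)$ along this path. Thus $t(x)\le-\psi(x)$.

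\emph{Lower bound.} Let $X$ be the union of the sets $\vphi_j(\overline\DD)$ over all charts except the vertex chart of $o$. We claim that the hyperbolic gradient of $\psi$ is at most $E$ on $X$. By Lemmas \ref{lem:potential} and \ref{lem:hyperbolic}(2), $|\psi|\le E$ outside $\{|w_o|<\delta/32\}$. The set $X$ misses $\{|w_o|<\delta/16\}$; for flat charts this uses $\gamma_o<1$. By Lemma \ref{lem:base} and \eqref{e:koebe},
\begin{equation}\label{e:base}
\sigma_o\ge-O(\ell)\ \text{ on }\{|w_o|\le\tfrac18\},\qquad\text{and so}\qquad u_o\ge-O(\ell)\ \text{ on }\overline\DD.
\end{equation}
Therefore $X$ is at hyperbolic distance at least $1/E$ from $\{|w_o|<\delta/32\}$. The interior gradient estimate for the equation $\Delta_{\mathrm{hyp}}\psi=1$ proves the claim.

Let $\Lambda$ be a large constant multiple of $\ell$. Take a path $x=x_0,x_1,\dots$ without repetitions that realizes $t(x)$. Let $x_k$ be its first node with
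$$u_{j(x_k)}(z(x_k))>-3\Lambda.$$
By \eqref{e:base}, every terminal node satisfies this inequality. So $x_k$ exists, and no earlier node is terminal.

For $i<k$, both $x_i$ and $x_{i+1}$ lie in $\vphi_{j(x_i)}(\overline\DD)\subset X$. By Lemma \ref{lem:hyperbolic}(4), they are joined in this set by a curve of hyperbolic length at most $2e^{1-\Lambda}$. Since $k\le E$, we get
$$|\psi(x_k)-\psi(x)|\le Ee^{-\Lambda}\le1,$$
once the constant in $\Lambda$ is large enough. Therefore $t(x)\ge a(x_k)\ge-3\Lambda-\psi(x)-1$.
\end{proof}

Let $U^*$ be the vector with entries $U^*(i,m)=u_i(\eta_m)$. For a node $x=(i,m)$, put $c(x)=\lambda_i(\eta_m)-\lambda_{j(x)}(z(x))$. By Lemmas \ref{lem:mean} and \ref{lem:hyperbolic}(3),
\begin{equation}\label{e:liouville}
U^*=c+PU^*-Re^{2U^*}+O(E2^{-D}),
\end{equation}
and $U^*$ and $c$ are bounded by $E$. Here and below, functions and products of vectors are taken entrywise. Algorithm \ref{alg:hyperbolic} applies Newton's method to \eqref{e:liouville}. In it, $C_1$ is an absolute constant, large enough that by Proposition \ref{prop:guess} the initial vector satisfies $0\le U-U^*\le2C_1\ell$.

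\begin{algorithm}[h]
\KwIn{A Delaunay triangulation of $\Su$, of genus $g\ge2$, and $\eps$}
\KwOut{A vector $U$ approximating $U^*$}
Build the charts, the matrices $P,R$ and the vector $c$\;
Find the vertex $o$ of Lemma \ref{lem:base}\;
Compute $f_o$ and the bottleneck values $t$\;
$U(x)\leftarrow\min\{-\frac12,\ f_o(x)-t(x)+\lambda_i(\eta_m)+C_1\ell\}$ for each node $x=(i,m)$\;
\For{$k=1,\dots,2D$}{
$\mu\leftarrow e^{2U}$,\quad $A\leftarrow P-2R\diag(\mu)$\;
Solve $(I-A)U'=c-R\big(\mu(1-2U)\big)$ with error $2^{-D}$\;
$U\leftarrow\min\{-\frac12,U'\}$\;
}
\caption{Computation of the hyperbolic metric.}\label{alg:hyperbolic}
\end{algorithm}

\begin{prop}\label{prop:newton}
Algorithm \ref{alg:hyperbolic} runs in expected time $nD^{O(1)}$, and its output satisfies $\|U-U^*\|_\infty\le3\xi$.
\end{prop}
\begin{proof}
Suppose that at the start of an iteration the error $y=U-U^*$ satisfies $-\xi\le y\le2C_1\ell$. Since $\mu\le\frac12$ and $2R\le P$, we have $P/2\le A\le P$. By \eqref{e:base}, $\mu\ge1/E$ at the nodes of the vertex chart of $o$. Since $\sum r_m=\frac1{16}$, the matrix $A$ is admissible. So the iteration takes expected time $nD^{O(1)}$.

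Let $\chi(s)=s-\frac12(1-e^{-2s})$, which is nonnegative. Subtracting \eqref{e:liouville} from the linear system, we find that its exact solution satisfies
$$(I-A)(U'-U^*)=2R\big(\mu\,\chi(y)\big)+O(E2^{-D}).$$
We also have $(I-A)\mathbf 1=2R\mu$. Hence the nonnegative matrix $2(I-A)^{-1}R\diag(\mu)$ has row sums equal to $1$. By Theorem \ref{thm:stability} and \eqref{e:D}, the computed solution satisfies
$$-\xi\le U'-U^*\le\max\chi(y)+\xi.$$
Truncation at $-\frac12$ preserves these bounds, because $U^*\le-1$.

The function $\chi$ is increasing on $[0,\infty)$. It satisfies $\chi(s)\le s-\frac16$ for $s\ge\frac14$, and $\chi(s)\le|s|/2$ for $|s|\le\frac14$. Thus the assumption on $y$ persists. The norm $\|y\|_\infty$ drops by at least $\frac18$ per iteration until it is at most $\frac14$, which takes $O(\ell)\le D$ iterations. From then on each iteration replaces it by at most $\frac12\|y\|_\infty+\xi$, and $D$ more iterations suffice.
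\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $g\ge2$, run Algorithm \ref{alg:hyperbolic}. For a point $x$ with address $(j,z)$, return
$$\tilde f(x)=\sum_mp_m(z)U(j,m)-\sum_mr_me^{2U(j,m)}-\lambda_j(z).$$
By \eqref{e:mean} and Proposition \ref{prop:newton}, the error is $O(\xi)\le\eps$.

If $g=1$, use Theorem \ref{thm:maps}(1) with all angles equal to $2\pi$.

If $g=0$, let $F$ be the map of Theorem \ref{thm:maps}(2) for any three vertices $v_1,v_2,v_3$, and write $|F'|=|dF|/|ds|$. We take
$$f=\log2+\log|F'|-\log(1+|F|^2).$$
The last term is a Lipschitz function of the potential $\log|F|$. Up to a constant, $\log|F'|$ is the potential with $o=v_1$, $\alpha_{v_3}=-1-1/\gamma_{v_3}$, and $\alpha_v=1-1/\gamma_v$ for $v\ne v_3$. By \eqref{e:ds}, that constant is $\log\gamma_{v_1}$ plus the regular part of $\log|F|$ at $v_1$. Proposition \ref{prop:linear} computes all of these quantities.
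\end{proof}

\appendix
\section{Construction of the charts}\label{a:atlas}

We prove Lemma \ref{lem:atlas}. Put $\beta=\delta/1000$.

\smallskip
\paragraph{\textbf{Cone charts}} Tile $\DD\setminus\{0\}$ by dyadic squares whose diameters lie between $\beta s(w)/10$ and $\beta s(w)$ at each of their points $w$. For each $v$, choose a center in the annulus $\delta/8\le|w|\le2^{-\gamma_v}$ in every square that meets this annulus. This gives $D^{O(1)}(1+1/\gamma_v)$ charts at $v$, and $nD^{O(1)}$ in all. A point of $\Omega_v$ with $d\le\frac12$ has an address in the vertex chart if $|w_v|\le\delta/8$. Otherwise it has an address in the chart of its square, which is found in a quadtree of depth $O(\ell)$.

\smallskip
\paragraph{\textbf{Cells}} Place each wedge in its own plane, with the apex at $0$. Tile that plane in the same way, with $|w|$ in place of $s(w)$. A \emph{cell} is an intersection of the wedge with a square that has positive area and meets $\{d\ge\frac1{10}\}$. There are $nD^{O(1)}$ cells. Since $d$ is continuous across wedges, each cell shares boundary segments with $O(1)$ cells, and we record the rigid motions $\Gamma$ that glue them. Choose a point $a_Q$ in the interior of each cell $Q$. Call $Q$ \emph{outer} if it meets $\{d\ge\frac12\}$. In that case $d(a_Q)\ge0.49$.

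Let $a$ be the chosen point of an outer cell, and put $\vphi(\zeta)=\exp_a(d(a)\zeta)$ for $\zeta\in\DD$. A \emph{lift} of a cell $Q$ is an orientation-preserving similarity $T$ from the plane of $Q$ to $\C$, such that its \emph{position} $T(a_Q)$ lies in $\DD_{1/2}$ and $\vphi\circ T$ is the natural map $Q\to\Su$. Lifted cells have diameter at most $2\beta$ and tile $\DD_{1/4}$. The lifts that share a side with $T$ have the form $T\Gamma$. One cell can have a great many lifts, and we must avoid listing them all.

\smallskip
\paragraph{\textbf{Symmetries}} A \emph{symmetry} is an orientation-preserving rigid motion $h$ with $\|h\|:=|h(0)|<1$ and $\vphi\circ h=\vphi$ on the convex set $\DD\cap h^{-1}\DD$. If two lifts $T,T'$ of one cell have nearby positions, then $T'T^{-1}$ is a symmetry. Inverses of symmetries are symmetries, and so are products whose norms sum to less than $1$.

A motion $h\ne\mathrm{id}$ that preserves $\vphi$ has no fixed point in $\DD$. Hence $|h'-1|\le\|h\|$, and
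\begin{equation}\label{e:displacement}
\tfrac12\|h\|\le|h(\zeta)-\zeta|\le\tfrac32\|h\|\qquad\text{on }\DD_{1/2}.
\end{equation}
Also $\|h\|\ge1/E$, by Lemma \ref{lem:geometry}.

We claim that all symmetries of norm at most $\frac1{10}$ are rotations about one point, or translations along one line. This is the commutator argument of the Margulis lemma. Let $h_0\ne\mathrm{id}$ be a symmetry of least norm; the minimum is attained because the fibers of $\vphi$ are discrete. Let $h\neq\mathrm{id}$ have $\|h\|\le\frac1{10}$. The commutator of $h_0$ and $h$ is a symmetry, and it is a translation of length at most $2\|h_0\|\|h\|<\|h_0\|$. So it is trivial. Thus $h$ and $h_0$ are rotations about the same point, or both are translations. If they were independent translations, the image under $\vphi$ of the parallelogram they span would be both compact and open. It would then be all of $\Su$, although $\vphi$ misses $\V$. This proves the claim.

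\begin{lem}\label{lem:explore}
One can compute a list of lifts such that every lift meeting $\DD_{1/4}$ has its position within $4\beta$ of that of a listed lift of the same cell. The time needed is $D^{O(1)}$ times the number of cells $Q$ with $\dist(a_Q,a)<d(a)/2$.
\end{lem}
\begin{proof}
Start with the lift at position $0$. From each listed lift $T$, generate the candidates $T\Gamma$. Accept a candidate if its position is in $\DD_{1/2}$ and is not within $\beta$ of the position of a listed lift of the same cell. Each cell is listed $O(\beta^{-2})$ times, which gives the time bound.

Suppose that every candidate rejected for proximity was itself already listed. Then the list contains all lifts meeting $\DD_{1/4}$, since these are connected through common sides, and we are done.

Otherwise we have found two distinct lifts of one cell within $\beta$ of each other. By \eqref{e:displacement}, they give a symmetry $h_1\ne\mathrm{id}$ with $\|h_1\|\le2\beta$. After $O(\ell)$ squarings we may assume that $\beta\le\|h_1\|\le2\beta$. Now restart the search, using the candidates $h_1^kT\Gamma$ with $|k|\le16$.

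We verify the conclusion by induction along chains of adjacent lifts meeting $\DD_{1/4}$. Let $T$ be such a lift, and let $T'$ be a listed lift of the same cell within $4\beta$ of it. Then $h=T'T^{-1}$ has norm at most $8\beta$. By the claim, $h$ and $h_1$ lie in a common one-parameter group, so $\|h_1^kh\|\le\|h_1\|\le2\beta$ for some $|k|\le16$. By \eqref{e:displacement}, the candidate $h_1^kT'\Gamma=(h_1^kh)T\Gamma$ is within $3\beta$ of the next lift $T\Gamma$. It is either accepted or within $\beta$ of a listed lift of its cell.
\end{proof}

\paragraph{\textbf{Flat charts}} Go through the outer cells. Whenever a cell is unmarked, make its point $a$ the center of a flat chart and apply Lemma \ref{lem:explore}. Mark each cell that has a listed lift $T$ with position within $8\beta$ of $0$, and store $(a,T)$ with that cell. Store with the chart one listed lift from each square of a $\beta$-grid that contains a listed position.

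By Lemma \ref{lem:explore}, every later center is at distance greater than $4\beta d(a)$ from $a$. Fix a cell $Q$. The centers $a$ with $\dist(a_Q,a)<d(a)/2$ satisfy $\frac23d(a_Q)\le d(a)\le2d(a_Q)$. They have preimages under $\exp_{a_Q}$ in $\DD_{d(a_Q)}$, and these are $2\beta d(a_Q)$-separated. So there are $O(\beta^{-2})$ such centers, and the total time is $nD^{O(1)}$.

\smallskip
\paragraph{\textbf{Addresses}} First suppose that $x$ is given in a wedge, or in polar coordinates on some $\Omega_v$. The case $d(x)\le\frac12$ was treated above. Otherwise we find the cell of $x$ by binary search. This cell is outer, so it carries a mark $(a,T)$. The address is $z=8T(x)$ in the chart centered at $a$, and $|z|\le80\beta$. This covers the points of vertex charts and cone charts. It also covers the points $|\zeta|\le1$ of flat charts with $d(a)\le0.8$, since these lie in $\Omega_v$.

Next let $x$ be the point $\zeta\in\overline\DD$ of a flat chart with $d(a)>0.8$. One of the stored lifts $T$ has its position within $8\beta$ of $\zeta/8$. Its cell is outer, and so carries a mark $(a',T')$ with $d(a)/d(a')\le\frac54$. The address is $z=8T'T^{-1}(\zeta/8)$ in the chart centered at $a'$, and $|z|\le8(8\beta+10\beta)\le\delta$. Whenever we pass from one flat chart to another, in either case, we also obtain the similarity between them.

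Finally let $x$ be given in a face. If it is within distance $1$ of a corner, we have its polar coordinates. Otherwise $d(x)\ge1$, and we walk to $x$ along the segment from the circumcenter of the face. The circumcenter is a corner of a wedge, which we record in advance together with the motion between the two planes. The open circumdisk is immersed in $\Su\setminus\V$ \cite{BS}. So each point $y$ of the segment satisfies $d(y)>|y-x|$ and $d(y)\ge1-|y-x|$, and hence $d(y)>\frac12$. At each step we advance by $d(a)/10$ in the current flat chart, or to $x$ if it is closer, and find a new address. We reach $x$ after $O(\ell)$ steps. This completes the proof of Lemma \ref{lem:atlas}.\qed

\end{document}
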